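\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hb}{\mathcal{H}_{\mathrm{b}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathscr{H}_{\alpha,\beta}}
\newcommand{\Has}{H_{\mathrm{as}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The zero-range bosonic trimer at every scattering length]
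{The bosonic trimer with zero-range interaction at every scattering length: spectrum and asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider three identical bosons in three dimensions with a two-body interaction of zero range. For every scattering length we determine all self-adjoint Hamiltonians of Ter-Martirosyan Skornyakov type, together with their entire spectrum. These Hamiltonians form a circle and are unbounded from below. Their eigenvalues are simple, have zero angular momentum, and are given by one universal analytic function. The singular continuous spectrum is empty. The continuum contains no eigenvalue, with the sole exception of a zero-energy state at an explicit geometric sequence of negative scattering lengths. The wave operators for the three-atom and atom-dimer channels exist and are complete. This extends Michelangeli's construction and bound state analysis at infinite scattering length to all scattering lengths, all angular momenta, and all energies.
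\end{abstract}

\maketitle

\tableofcontents

\section{Introduction. Away from unitarity and into the continuum.}

Three identical bosons with a two-body interaction of zero range are described by two numbers: the scattering length $a$, which enters the contact condition of Skornyakov and Ter-Martirosyan \cite{STM}, and a three-body parameter, whose necessity was recognised by Danilov \cite{Danilov}. Our purpose is to give the complete spectral decomposition of this system for all values of both.

In the \emph{physical} literature the bound states are organised by Efimov's radial law \cite{Efimov,BH}, according to which all levels are rescaled copies of one curve in the plane of $1/a$ and the energy. The zero-energy problem was solved through difference equations by Macek, Ovchinnikov, and Gasaneo \cite{MOG} and by Gogolin, Mora, and Egger \cite{GME,MGE}; the latter authors found the scattering lengths at which a trimer dissolves into three atoms. The slope of the curve at unitarity ($a=\infty$) was computed in \cite{CW}, and a formal expansion at its endpoint appears in the recent work \cite{Wang}. These studies concern the $s$-wave integral equation rather than a self-adjoint Hamiltonian.

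The \emph{mathematical} literature begins with the announcements of Minlos and Faddeev \cite{MF1,MF2}, who found a one-parameter family of extensions with eigenvalues diverging to $-\infty$; see \cite{MM} for unequal masses. The work closest to ours is that of Michelangeli \cite{M}, presented also in \cite{GM}. It classifies the self-adjoint extensions of the minimal operator and shows that the natural space for the coefficients of the contact singularity, the `charges', is $H^{-1/2}$ rather than $L^2$. It then constructs Hamiltonians $\mathscr{H}_{0,\beta}$ at unitarity and computes their negative $s$-wave eigenvalues \cite[Theorems 7.1 and 7.4]{M}. Finite scattering lengths and the dynamics are left there as open directions. For non-zero angular momenta a closed semi-bounded form was obtained by Basti and Teta \cite{BT}. Later work has mostly turned to modified, semi-bounded models \cite{BCFT,FFT}.

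We keep the unmodified model and the framework of \cite{M}. Let $\Sigma=-1/a^2$ if $0<a<\infty$ and $\Sigma=0$ otherwise. Theorems \ref{thm:class}, \ref{thm:bound}, and \ref{thm:cont} establish the following for every $a\in(\R\setminus\{0\})\cup\{\infty\}$.
\begin{itemize}
\item The self-adjoint extensions that satisfy the contact condition, with charges a priori only in $H^{-1/2}$, form exactly one circle. There is no freedom at non-zero angular momentum.
\item For each of them the spectrum below $\Sigma$ consists of simple $s$-wave eigenvalues that obey the radial law. They accumulate at $\Sigma$ only at unitarity.
\item There is no eigenvalue in $[\Sigma,\infty)$, except for a simple eigenvalue at zero when $a$ belongs to an explicit negative geometric sequence.
\item There is no singular continuous spectrum, and every state orthogonal to the bound states evolves asymptotically as a superposition of three free atoms and, if $0<a<\infty$, of an atom and a dimer.
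\end{itemize}
The family in the first item is the one envisaged by Minlos and Faddeev; the point is that it is exhaustive. The radial law and the exceptional values of $a$ are those predicted in \cite{Efimov,GME}. To our knowledge, the absence of embedded eigenvalues and the last item have not been proved before for this model.

The main difficulty is the exclusion of embedded eigenvalues. Between $\Sigma$ and $0$ they are not ruled out by general principles, and here two real parameters are available to produce one. We show that such an eigenfunction would be analytic in an unusually wide strip, and that it would then satisfy two quadratic identities, a combination of which has a definite sign (Proposition \ref{prop:vanish}). At positive energies we show that the charge would be a collision invariant on the energy shell, hence a polynomial in a ball, and finally a polynomial everywhere (Proposition \ref{prop:invert}).

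\medskip

\textbf{Notation.} We work in the momentum representation throughout. Vectors of $\R^3$ are in bold face, $p=|\pp|$, and $H^s:=L^2(\R^3,(1+p^2)^s\ud\pp)$. Scalar products are anti-linear in the first entry. The hat is reserved for the one-dimensional transform $\widehat f(s)=\int_\R e^{-\ii sx}f(x)\,\ud x$.

\section{The minimal operator and the contact condition}

\subsection{Charges}

Let $\pp_3:=-\pp_1-\pp_2$, and let $\Hb$ be the subspace of $L^2(\R^6,\ud\pp_1\ud\pp_2)$ of the functions invariant under permutations of $\pp_1,\pp_2,\pp_3$. The free Hamiltonian $H_0$ is the multiplication on $\Hb$ by $h(\pp_1,\pp_2)$, where
\[
h(\pp,\qq):=p^2+q^2+\pp\cdot\qq=\tfrac34p^2+|\qq+\tfrac12\pp|^2 .
\]
The trace $(\tau\phi)(\pp):=\int\phi(\pp,\qq)\,\ud\qq$ maps $\D(H_0)$ into $H^{1/2}$, and the minimal operator $\mathring H$ is the restriction of $H_0$ to $\ker\tau$. For $z\in\C\setminus[0,\infty)$ set
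\[
G_z\xi:=\frac{\xi(\pp_1)+\xi(\pp_2)+\xi(\pp_3)}{h-z},
\qquad\text{so that}\qquad G_z-G_w=(z-w)(H_0-z)^{-1}G_w .
\]
We take from \cite[Sect.~2.3]{M} that $G_z:H^{-1/2}\to\Hb$ is bounded and injective, and that $\D(\mathring H^*)$ consists of the functions
\begin{equation}\label{eq:dec}
g=\phi+G_z\xi,\quad \phi\in\D(H_0),\ \xi\in H^{-1/2},\qquad (\mathring H^*-z)g=(H_0-z)\phi .
\end{equation}
The decomposition is unique, and the \emph{charge} $\xi$ does not depend on $z$. This is stated in \cite{M} for $z<0$, and extends to the other $z$ by the formula for $G_z-G_w$.

\subsection{The Ter-Martirosyan Skornyakov condition}

Fix $\alpha\in\R$. As in \cite[Sect.~4.2]{M}, a function \eqref{eq:dec} satisfies the \emph{TMS condition} if, for a.e.~$\pp$,
\begin{equation}\label{eq:TMS}
\int_{q<R}g(\pp,\qq)\,\ud\qq=(4\pi R+\alpha)\,\xi(\pp)+o(1)\qquad\text{as }R\to\infty .
\end{equation}
A \emph{TMS extension} is a self-adjoint extension of $\mathring H$ on whose whole domain \eqref{eq:TMS} holds. We write
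\[
\mu:=\frac1a:=-\frac{\alpha}{2\pi^2},\qquad \Sigma:=-\max\{\mu,0\}^2 .
\]
This normalisation of $a$ makes the dimer energy equal to $-1/a^2$; it differs by a constant factor from that of \cite{M}. Define $d_z(p):=(\frac34p^2-z)^{1/2}$ with $\re d_z>0$, and
\begin{equation}\label{eq:T}
T(z):=d_z-X(z),\qquad (X(z)\xi)(\pp):=\frac1{\pi^2}\lim_{R\to\infty}\int_{q<R}\frac{\xi(\qq)\,\ud\qq}{h(\pp,\qq)-z}.
\end{equation}
For $\xi\in L^2$ the integral converges absolutely. The operator $T_\lambda$ of \cite{M} is $2\pi^2T(-\lambda)$.

One has $\int_{q<R}(h-z)^{-1}\ud\qq=4\pi R-2\pi^2d_z+o(1)$. The substitution $\qq\mapsto-\pp-\qq$ turns the contribution of $\xi(\pp_3)$ to \eqref{eq:TMS} into that of $\xi(\pp_2)$ over a shifted ball. By the Cauchy-Schwarz inequality the shift costs $O(R^{-1/2})$ when $\xi\in H^{-1/2}$. Thus \eqref{eq:TMS} holds if and only if the limit in \eqref{eq:T} exists a.e.~and
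\begin{equation}\label{eq:bc}
\tau\phi=2\pi^2(T(z)-\mu)\xi .
\end{equation}

From now on the adjoint of $G_z$ is taken with respect to $L^2$-charges, so that $G_{\bar z}^*=3\tau(H_0-z)^{-1}$. Applying $\tau$ to $G_z-G_w$, and using $\int|k^2+d^2|^{-2}\ud\kk=\pi^2/\re d$, we obtain on $L^2$
\begin{equation}\label{eq:diff}
T(w)-T(z)=\frac{z-w}{6\pi^2}\,G_{\bar z}^*G_w,\qquad
\|G_z\xi\|^2\leqslant9\pi^2\int\frac{|\xi|^2}{\re d_z}\,\ud\pp .
\end{equation}
In particular $\|\partial_\lambda T(-\lambda)\|\leqslant\frac32\lambda^{-1/2}$. Hence, with $T(0)$ also defined by \eqref{eq:T}, the difference $T(-\lambda)-T(0)$ is bounded on $L^2$ and norm continuous in $\lambda\geqslant0$. Finally, if $g,g'$ satisfy the TMS condition and their charges $\xi,\xi'$ lie in $L^2$, then \eqref{eq:dec} and \eqref{eq:bc} give
\begin{equation}\label{eq:green}
\begin{split}
&\langle g',\mathring H^*g\rangle-\langle\mathring H^*g',g\rangle=6\pi^2[\xi',\xi],\\
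&[\xi',\xi]:=\langle\xi',T(-\lambda)\xi\rangle-\langle T(-\lambda)\xi',\xi\rangle .
\end{split}
\end{equation}
By \eqref{eq:diff} the form $[\cdot,\cdot]$ does not depend on $\lambda>0$.

\subsection{Partial waves}

By a \emph{sector} we mean the space of the charges $p^{-1}v(p)Y(\pp/p)$, where $Y$ is a fixed normalised spherical harmonic of degree $\ell$. In terms of the reduced function $v\in L^2(\R^+,\ud p)$, the operator $X(z)$ has the symmetric kernel
\begin{equation}\label{eq:Xl}
X_\ell(z;p,q)=\frac2\pi\int_{-1}^1\frac{pq\,P_\ell(u)\,\ud u}{p^2+q^2+pqu-z},
\end{equation}
where $P_\ell$ is the Legendre polynomial.

\section{Non-zero angular momenta}

For $\lambda\geqslant0$ put $N:=p^2+q^2+\lambda$ and $b:=pq/N\leqslant\frac12$. Then
\begin{equation}\label{eq:series}
X_\ell(-\lambda;p,q)=(-1)^\ell\,\frac4\pi\sum_{n=\ell,\ell+2,\dots}c_{\ell n}\,b^{n+1},\qquad c_{\ell n}:=\frac12\int_{-1}^1u^nP_\ell(u)\,\ud u .
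\end{equation}
Rodrigues' formula and the Cauchy-Schwarz inequality give $0\leqslant c_{\ell n}\leqslant(2\ell+1)^{-1}$. We shall use Schur's bound: a kernel $S\geqslant0$, homogeneous of degree $-1$, has norm at most $\int_0^\infty S(1,q)q^{-1/2}\ud q$ on $L^2(\R^+)$.

\subsection{Mapping properties}

Let $H^s_\perp$ be the orthogonal complement in $H^s$ of the radial functions. For $\xi\in H^{-1/2}_\perp$ the limit in \eqref{eq:T} always exists. Indeed, one may subtract $1/N$ from $1/(h+\lambda)$, which leaves a kernel of order $q^{-3}$.

\begin{lemma}\label{lem:iso}
For $\lambda>0$ and $s\in[-\frac12,\frac32]$, the map $T(-\lambda):H^s_\perp\to H^{s-1}_\perp$ is an isomorphism. It is symmetric on $H^1_\perp$ with respect to $L^2$.
\end{lemma}

\begin{proof}
For $\ell\geqslant1$, \eqref{eq:series} gives $|X_\ell|\leqslant\frac{16}{9\pi}b^2$. Moreover $d_{-\lambda}\geqslant\frac{\sqrt3}2p$. After conjugation by $(1+p^2)^{s/2}$, the kernel of $d_{-\lambda}^{-1}X(-\lambda)$ is therefore dominated by
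\[
\frac{32}{9\sqrt3\,\pi}\,\frac{pq^2}{(p^2+q^2)^2}\,\max\{1,(p/q)^s\}.
\]
Its norm is at most
\[
\frac{32}{9\sqrt3\,\pi}\int_0^\infty\frac{\max\{1,q^2\}}{(1+q^2)^2}\,\ud q=\frac{8(\pi+2)}{9\sqrt3\,\pi}<1,
\]
uniformly in $\ell$, and a Neumann series gives the first claim. The same bound with $s=1$ justifies Fubini's theorem for the second.
\end{proof}

\subsection{A virial argument}

\begin{lemma}\label{lem:virial}
If $\lambda\geqslant0$, $\mu\in\R$, $\xi\in H^1_\perp$, and $T(-\lambda)\xi=\mu\xi$, then $\xi=0$.
\end{lemma}

\begin{proof}
We may work in one sector with $\ell\geqslant1$. The dilate $\xi_\rho(\pp):=\xi(\pp/\rho)$ satisfies $T(-\rho^2\lambda)\xi_\rho=\rho\mu\xi_\rho$. Therefore
\[
(\rho-1)\mu\langle\xi,\xi_\rho\rangle=\langle\xi,(T(-\rho^2\lambda)-T(-\lambda))\xi_\rho\rangle .
\]
Dividing by $\rho-1$ and letting $\rho\to1$ gives $\langle\xi,(1-2\lambda\partial_\lambda)T(-\lambda)\xi\rangle=0$, where the derivative term is absent if $\lambda=0$. Explicitly,
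\begin{equation}\label{eq:virial}
\langle\xi,W\xi\rangle=\langle\xi,Z\xi\rangle,\qquad W(p):=\frac{3p^2}{4d_{-\lambda}(p)},
\end{equation}
where, with $y:=1-\lambda/N\in[0,1]$, the operator $Z$ has kernel
\[
Z(p,q)=(-1)^\ell\,\frac4\pi\sum_nc_{\ell n}\,b^{n+1}\big(1+2(n+1)(1-y)\big).
\]
Each kernel $(pq)^nN^{-m}$ is positive semi-definite, as one sees by writing $N^{-m}$ as a Laplace transform. So $Z\leqslant0$ for odd $\ell$, and \eqref{eq:virial} forces $\xi=0$.

For even $\ell\geqslant2$, summing the series with $b\leqslant\frac12$ gives
\[
0\leqslant Z(p,q)\leqslant\frac4{5\pi}\,b^3\Big(\frac43+10(1-y)\Big).
\]
We also have $(W(p)W(q))^{-1/2}\leqslant4\sqrt N/(3pq)$ and $y^{5/2}(\frac43+10(1-y))\leqslant\frac43+\frac{40}{27}<3$. Since $N=(p^2+q^2)/y$, the kernel of $W^{-1/2}ZW^{-1/2}$ is dominated by $\frac{16}{5\pi}p^2q^2(p^2+q^2)^{-5/2}$. Its norm is at most $\frac{16}{5\pi}\int_0^\infty q(1+q^2)^{-2}\ud q=\frac8{5\pi}<1$. Again \eqref{eq:virial} forces $\xi=0$.
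\end{proof}

\section{Zero angular momentum}

\subsection{Reduction to the line}

Fix $\kappa>0$. To a radial charge $\xi$ we associate the odd function $\theta$ on $\R$ given by
\[
\theta(x):=p\,d_{-\kappa^2}(p)\,\xi(p),\qquad p=\tfrac{2\kappa}{\sqrt3}\sinh x,\quad x>0 .
\]
This substitution goes back to \cite{MF1,MF2}. It yields \cite[Sect.~6.1]{M}
\begin{equation}\label{eq:line}
p\,(T(-\kappa^2)\xi)(p)=(\theta-k*\theta)(x)=:f(x),\qquad k(x):=\frac4{\pi\sqrt3}\log\frac{2\cosh x+1}{2\cosh x-1},
\end{equation}
where the convolution is a limit of symmetric truncations, and
\[
\gamma(s):=1-\widehat k(s)=1-\frac8{\sqrt3}\,\frac{\sinh\frac\pi6s}{s\cosh\frac\pi2s}.
\]
Let $L^2_\sigma$ be the space of odd functions whose product with $(\cosh x)^\sigma$ is in $L^2(\R)$. Then $\xi\in H^s$ if and only if $\theta\in L^2_{s-1/2}$, and $T(-\kappa^2)\xi\in H^s$ if and only if $f\in L^2_{s+1/2}$.

\begin{lemma}\label{lem:symbol}
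In the strip $|\im s|<2$ the function $\gamma$ has simple poles at $\pm\ii$, simple real zeros at $\pm s_0$ \textup{(}$s_0\approx1.00624$\textup{)}, and no other zeros or poles. On $\R$ it has the sign of $s^2-s_0^2$. In particular $\gamma_1:=\gamma'(s_0)>0$.
\end{lemma}

\begin{proof}
Expansion in partial fractions gives
\[
s\coth(\tfrac\pi2s)\,\gamma(s)=\frac2\pi-\frac8{3\sqrt3}+\frac4\pi\sum_{n\geqslant1}\Big(1+\frac{4\sin\frac{2\pi n}3}{\sqrt3\,n}\Big)\frac{s^2}{s^2+4n^2}.
\]
The coefficients of the series are non-negative. So the right side is non-real when $s^2$ is non-real, and is increasing with positive derivative in $s^2>-4$. It is negative at $s=0$ and positive for large real $s$. In the strip, the factor $s\coth(\frac\pi2s)$ is analytic and vanishes only at $\pm\ii$, simply.
\end{proof}

The function $\gamma-1$ decays exponentially on horizontal strips. Therefore
\[
\nu(x):=\frac1{2\pi}\,\mathrm{PV}\!\int_\R e^{\ii sx}\Big(\frac1{\gamma(s)}-1\Big)\ud s
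\]
is real, even, smooth, and bounded together with its derivatives. A shift of the contour gives
\begin{equation}\label{eq:nu}
\nu(x)=-\gamma_1^{-1}\sin s_0|x|+\nu_1(x),\qquad\nu_1(x)=O(e^{-3|x|/2}).
\end{equation}

\subsection{Large momentum behaviour of the charges}

Define
\[
\D:=H^1\dotplus\operatorname{span}\{\mathbf 1_{\{p>1\}}\,p^{-2+\ii s_0},\ \mathbf 1_{\{p>1\}}\,p^{-2-\ii s_0}\},
\]
normed as a direct sum. It embeds continuously in $H^{1/4}$.

\begin{lemma}\label{lem:reg}
Let $\xi\in H^{-1/2}$ be radial and such that $T(-\kappa^2)\xi$ exists a.e.
\begin{itemize}
\item[(i)] If $T(-\kappa^2)\xi\in H^{-1}$, then $\xi\in L^2$.
\item[(ii)] $T(-\kappa^2)\xi\in L^2$ if and only if $\xi\in\D$. Such charges correspond bijectively to the pairs $(f,A)\in L^2_{1/2}\times\C$ through
\begin{equation}\label{eq:rep}
\theta=f+\nu*f+A\sin s_0x .
\end{equation}
With $B:=\gamma_1^{-1}\int_\R f(x)\sin s_0x\,\ud x$, one has
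\begin{equation}\label{eq:tail}
e^{x/2}(\theta-A\sin s_0x-B\cos s_0x)\in L^2(\R^+).
\end{equation}
\item[(iii)] For radial $\xi,\xi'\in\D$ one has $[\xi',\xi]=\frac{4\pi\gamma_1}{\sqrt3}(\overline{A'}B-\overline{B'}A)$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $\theta\in L^2_{-1}$ and $f=0$ imply $\theta=A\sin s_0x$. Since $k(x)=ce^{-|x|}+O(e^{-3|x|})$ with $c>0$, we have for $y>0$
\[
k(x-y)-k(x+y)=2ce^{-y}\sinh x+O(e^{2|x|-2y}).
\]
Let $\theta_R:=\mathbf 1_{[-R,R]}\theta$. The a.e.~convergence of $k*\theta_R$ thus implies that $\int_0^Re^{-y}\theta\,\ud y$ converges, and hence that $|k*\theta_R|\leqslant Ce^{2|x|}$ uniformly in $R$. Put $j(x):=\frac43e^{-3|x|}$ and $k_1:=j+k-j*k$. The function
\[
1-\widehat{k_1}(s)=\frac{s^2+1}{s^2+9}\,\gamma(s)
\]
is analytic for $|\im s|<3$, and $k_1(x)=O(e^{-5|x|/2})$. Dominated convergence gives $\theta-j*\theta=(k-j*k)*\theta$, that is, $\theta=k_1*\theta$.

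We now apply \cite[Theorem 146]{Tit}: if $e^{2|x|}k_1\in L^1$, $e^{-|x|}\theta\in L^2$, and $\theta=k_1*\theta$, then $\theta$ is a linear combination of functions $x^me^{\ii sx}$, where $s$ is a zero of $1-\widehat{k_1}$ in $|\im s|\leqslant1$ of order greater than $m$. By Lemma \ref{lem:symbol} and oddness, $\theta=A\sin s_0x$.

For odd, compactly supported $f$, a solution of $\theta-k*\theta=f$ is $f+\nu*f$. By \eqref{eq:nu} it differs by a multiple of $\sin s_0x$ from
\[
\mathcal Vf:=f+\nu_1*f-\frac2{\gamma_1}\int_0^x\sin(s_0(x-y))f(y)\,\ud y .
\]
Both $\mathcal V$ and convolution with $k$ are bounded on $L^2_{-1/2}$. So for every $f\in L^2_{-1/2}$ the solutions in $L^2_{-1}$ are exactly the functions $\mathcal Vf+\mathrm{const}\cdot\sin s_0x$, and they lie in $L^2_{-1/2}$. This proves (i).

If $f\in L^2_{1/2}\subset L^1$, the solutions can be written as in \eqref{eq:rep}, and
\[
\theta-A\sin s_0x-B\cos s_0x=f+\nu_1*f-\frac2{\gamma_1}\int_x^\infty\sin(s_0(y-x))f(y)\,\ud y .
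\]
Young's inequality gives \eqref{eq:tail}. Since $x=\log(\sqrt3p/\kappa)+O(p^{-2})$, \eqref{eq:tail} says that
\begin{equation}\label{eq:ptail}
\xi-\mathbf 1_{\{p>1\}}\frac2{\sqrt3\,p^2}\Big(A\sin\big(s_0\log\tfrac{\sqrt3p}\kappa\big)+B\cos\big(s_0\log\tfrac{\sqrt3p}\kappa\big)\Big)\in H^1 ,
\end{equation}
so $\xi\in\D$. Conversely, $\theta\mapsto\theta-k*\theta$ is bounded on $L^2_{1/2}$, annihilates $\sin s_0x$, and maps $\sgn(x)\cos s_0x$ to a function that is $O(e^{-|x|})$. This proves (ii).

Finally, $\langle\xi',T(-\kappa^2)\xi\rangle=\frac{4\pi}{\sqrt3}\int_\R\overline{\theta'}f\,\ud x$. By \eqref{eq:rep} the last integral is $\gamma_1\overline{A'}B$ plus a Hermitian form in $f',f$. This gives (iii).
\end{proof}

\subsection{Two vanishing results}

For radial $\xi\in L^2$ the equation $T(-\kappa^2)\xi=\mu\xi$ reads
\begin{equation}\label{eq:radial}
\theta-k*\theta=t\,\frac\theta{\cosh x},\qquad\theta\in L^2_{-1/2},\qquad t:=\frac\mu\kappa .
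\end{equation}
Lemma \ref{lem:reg}(ii) applies to its solutions. The range $t\geqslant1$ corresponds to the energies $-\kappa^2\in[\Sigma,0)$.

\begin{proposition}\label{prop:vanish}
A solution of \eqref{eq:radial} with $t\in\R$ vanishes identically in each of the following cases: \textup{(i)} $t\geqslant1$; \textup{(ii)} $A=B=0$.
\end{proposition}

No three-body condition is assumed in (i). The symmetrisation used in its proof is the Lyapunov identity familiar from the theory of Hankel operators; see \cite{MPT}.

\begin{proof}
We may take $\theta$ real. Set $w:=\theta/\cosh x\in L^2_{1/2}$ and $u:=\widehat w$. On $\R$ the function $u$ is smooth, odd, and purely imaginary. By \eqref{eq:rep}, $\theta\in L^2+L^\infty$, and in the sense of distributions
\begin{equation}\label{eq:gu}
\gamma\,\widehat\theta=t\,u .
\end{equation}

(i) \emph{Analyticity.} Say that a function is of class $b$ if it extends analytically to $|\im x|<b$ and is bounded on each smaller strip. The kernel $k$ is analytic for $|\im x|<\frac\pi3$ and is $O(e^{-|\re x|})$ on smaller strips. Hence $k*\theta$ is of class $\frac\pi3$. By a shift of the contour, it is of class $b+\frac\pi3$ whenever $\theta$ is of class $b$. On the other hand, \eqref{eq:radial} gives
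\[
w=\frac{k*\theta}{\cosh x-t}.
\]
For $t\geqslant1$, all zeros of the denominator in $|\im x|<2\pi$ are real. They are removable singularities of the quotient, because $w\in L^2$. So, for $b\leqslant2\pi$, the function $\theta=w\cosh x$ is of class $b$ as soon as $k*\theta$ is. After six steps both $\theta$ and $w$ are of class $2\pi$.

In particular $w=O(e^{-|\re x|})$ for $|\im x|\leqslant\frac{7\pi}4$, whence $u(s)=O(e^{-7\pi|s|/4})$. By \eqref{eq:gu}, $\widehat\theta$ is the sum of a compactly supported distribution and a function with the same bound. It can thus be paired with smooth functions that are $O(e^{3\pi|s|/2})$ together with their derivatives, and Fubini's theorem holds for such pairings. We write them as integrals.

\emph{Two identities.} Put $r:=e^{\pi s}$ and $r':=e^{\pi s'}$. Since $\theta=w\cosh x$ vanishes at $-\ii\pi/2$ and at $-3\ii\pi/2$, Fourier inversion gives
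\begin{equation}\label{eq:moments}
\int r^{1/2}\,\widehat\theta(s)\,\ud s=\int r^{3/2}\,\widehat\theta(s)\,\ud s=0 .
\end{equation}
The transform of $1/\cosh x$ is $\pi/\cosh\frac\pi2s$. Hence
\[
u(s)=\int\frac{\sqrt{rr'}}{r+r'}\,\widehat\theta(s')\,\ud s',\qquad
r\,u(s)=-\int\frac{r'\sqrt{rr'}}{r+r'}\,\widehat\theta(s')\,\ud s',
\]
where the second formula follows from the first and \eqref{eq:moments}. Use the first for $m=1$ and the second for $m=3$, and symmetrise in $s,s'$:
\[
\int r^mu\,\widehat\theta\,\ud s=\pm\iint\frac r{r+r'}(rr')^{m/2}\,\widehat\theta(s)\widehat\theta(s')\,\ud s\,\ud s'=\pm\frac12\Big(\int r^{m/2}\,\widehat\theta\,\ud s\Big)^2=0 .
\]
Since $u\widehat\theta$ is even, the left side vanishes also for $m=-1,-3$.

\emph{Conclusion.} The weight $\omega(s):=\cosh\pi s\,(\cosh2\pi s-\cosh2\pi s_0)$ is a linear combination of $r^{\pm1}$ and $r^{\pm3}$. By Lemma \ref{lem:symbol}, $\omega/\gamma$ is smooth and strictly positive. Thus \eqref{eq:gu} gives
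\begin{equation}\label{eq:sign}
0=\int\omega\,u\,\widehat\theta\,\ud s=-t\int\frac\omega\gamma\,|u|^2\,\ud s ,
\end{equation}
and $u=0$.

(ii) For $t=0$ the claim follows from \eqref{eq:rep}. Let $t\ne0$. By \eqref{eq:tail}, $\theta\in L^2_{1/2}$. So $u$ is analytic for $|\im s|<\frac32$ and bounded for $|\im s|\leqslant1$, and $2\widehat\theta(s)=u(s+\ii)+u(s-\ii)$. By \eqref{eq:gu}, $u(\pm s_0)=0$. This time take
\[
\omega(s):=\frac{\cosh\pi s}{\cosh2\pi s-\cosh2\pi s_0},\qquad\text{so that}\qquad\omega(s+\ii)=-\omega(s).
\]
The function $\omega(s)u(s)u(s-\ii)$ has no poles in $0\leqslant\im s\leqslant1$ and decays exponentially there. Equating its integrals over the two boundary lines gives $\int\omega u\widehat\theta\,\ud s=0$. Again $\omega/\gamma>0$, and \eqref{eq:sign} yields $u=0$.
\end{proof}

\subsection{The equation at zero energy}

At zero energy the problem becomes a first-order difference equation, as in \cite{MOG,GME,MGE}. Set
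\begin{equation}\label{eq:phi0}
\begin{split}
\varrho(s)&:=\gamma(s)\,\frac{\cosh\pi s+\cosh\pi s_0}{\cosh\pi s-\cosh\pi s_0},\\
\varphi_0&:=\frac12\,\mathrm{PV}\!\int_\R\log\varrho(s)\,\coth\pi(s_0-s)\,\ud s\approx0.284 .
\end{split}
\end{equation}
In $|\im s|<1$ the function $\varrho$ is even, analytic, and zero-free. It is positive on $\R$ and tends to $1$ exponentially.

\begin{proposition}\label{prop:zero}
For $\mu\geqslant0$ the equation $T(0)\xi=\mu\xi$ has no non-zero radial solution in $\D$. For $\mu<0$ it has exactly one, up to a constant factor. This solution satisfies $p^{-1/2}\xi\in L^2$ and, suitably normalised,
\begin{equation}\label{eq:zerotail}
\xi-\mathbf 1_{\{p>1\}}\,p^{-2}\sin\Big(s_0\log\frac{\sqrt3\,p}{2|\mu|}+\varphi_0\Big)\in H^1 .
\end{equation}
\end{proposition}

\begin{proof}
In this proof let $\theta(x):=p^2\xi(p)$ for $x\in\R$, with $p=\frac2{\sqrt3}|\mu|e^x$ if $\mu\neq0$ and $p=e^x$ if $\mu=0$. By \eqref{eq:Xl} the equation becomes
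\begin{equation}\label{eq:zeroline}
\theta-k*\theta=\sgn(\mu)\,e^{-x}\theta .
\end{equation}
The condition $\xi\in\D$ means that $\theta$ is the sum of a function in $e^{-|x|/2}L^2(\R)$ and a combination of $\mathbf 1_{\{x>0\}}e^{\pm\ii s_0x}$. In particular $e^{-x/2}\theta\in L^2$. If $\mu=0$, then $\gamma\widehat\theta=0$ on the line $\im s=-\frac12$, so $\theta=0$.

Let $\mu\ne0$. Then \eqref{eq:zeroline} gives $e^{-3x/2}\theta\in L^2$. Hence $\widehat\theta$ is meromorphic in $-\frac32<\im s<\frac12$, with at most simple poles at $\pm s_0$. It tends to zero at infinity in $-1\leqslant\im s\leqslant0$, and it satisfies $\gamma(s)\widehat\theta(s)=\sgn(\mu)\widehat\theta(s-\ii)$. The function $F:=(\cosh\pi s-\cosh\pi s_0)\widehat\theta$ is therefore analytic and $o(e^{\pi|\re s|})$ on this closed strip, and
\[
F(s-\ii)=-\sgn(\mu)\,\varrho(s)F(s).
\]
Define
\[
L(s):=\frac1{2\ii}\int_\R\log\varrho(\sigma)\,\coth\pi(\sigma-s)\,\ud\sigma,\qquad-1<\im s<0 .
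\]
Moving the line of integration continues $L$ to $-2<\im s<1$, boundedly on smaller strips. The Plemelj formula gives $L(s-\ii)-L(s)=\log\varrho(s)$ and $\im L(s_0)=\varphi_0$. Also $L(-s_0)=\overline{L(s_0)}$.

It follows that $Fe^{-L}$ extends to an entire function that is multiplied by $-\sgn\mu$ under $s\mapsto s-\ii$ and is $o(e^{\pi|\re s|})$. Its Laurent series in $e^{\pi s}$ reduces to a constant, which must vanish if $\mu>0$. If $\mu<0$, then up to a factor
\[
\widehat\theta(s)=\frac{e^{L(s)}}{\cosh\pi s-\cosh\pi s_0}.
\]

Conversely, this function is analytic and exponentially decaying in $-2<\im s<0$, and satisfies the difference equation with $\mu<0$. Its inverse transform along $\im s=-\frac12$ thus solves \eqref{eq:zeroline}, with $e^{-x/2}\theta\in L^2$ and $e^{-x}\theta\in L^2$. The latter property means $p^{-1/2}\xi\in L^2$. Moving the line to $\im s=\frac34$ and collecting the residues at $\pm s_0$ gives $\theta=C\sin(s_0x+\varphi_0)+O(e^{-3x/4})$ with $C\ne0$. This is \eqref{eq:zerotail}.
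\end{proof}

\section{Classification of the Hamiltonians}

For $\kappa_*>0$ set $\beta:=\cot(s_0\log(\sqrt3/\kappa_*))\in\R\cup\{\infty\}$, and
\[
\D_\beta:=H^1\dotplus\C\,\mathbf 1_{\{p>1\}}\,p^{-2}\sin\Big(s_0\log\frac{\sqrt3\,p}{\kappa_*}\Big),\qquad\kappa_n:=\kappa_*e^{\pi n/s_0}\quad(n\in\mathbb Z).
\]
The space $\D_\beta$ and the set $\{\kappa_n\}$ depend only on $\beta$. By \eqref{eq:ptail}, a charge of $\D$ lies in $\D_\beta$ exactly when the coefficients of its radial part at the scale $\kappa$ satisfy
\begin{equation}\label{eq:lineAB}
(A,B)\in\C\cdot\big(\cos(s_0\log\tfrac\kappa{\kappa_*}),\ \sin(s_0\log\tfrac\kappa{\kappa_*})\big).
\end{equation}
By Lemmas \ref{lem:iso} and \ref{lem:reg}(iii), $T(-\lambda)$ is symmetric on $\D_\beta$. At the energy $z_0:=-\kappa_*^2e^{\pi/s_0}$, condition \eqref{eq:lineAB} reads $A=0$. So Lemmas \ref{lem:iso} and \ref{lem:reg}(ii) show that $T(z_0):\D_\beta\to L^2$ is an isomorphism. Consequently $T(z_0)$ is self-adjoint in $L^2$ on $\D_\beta$, and so are its bounded perturbations $T(-\lambda)$, $\lambda\geqslant0$.

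For $z\notin[\Sigma,\infty)$ define
\begin{equation}\label{eq:K}
\begin{split}
&m_z:=\frac{d_{z_0}}{d_z-\mu},\qquad K(z):=X(z)m_z-X(z_0),\\
&\text{so that}\qquad(T(z)-\mu)\,m_z=T(z_0)-K(z).
\end{split}
\end{equation}

\begin{lemma}\label{lem:fred}
For $z\notin[\Sigma,\infty)$ the map $T(z)-\mu:\D_\beta\to L^2$ is Fredholm of index zero. It is invertible if $z\notin\R$.
\end{lemma}

\begin{proof}
The functions $m_z^{\pm1}$ are bounded and equal to $1+O(p^{-1})$ at infinity, so $m_z$ is an automorphism of $\D_\beta$. The kernel of $K(z)$ on $\R^3\times\R^3$ is bounded by
\begin{equation}\label{eq:Kfar}
C(1+p^2+q^2)^{-1}(1+q)^{-1}.
\end{equation}
Hence $K(z):H^{1/4}\to L^2$ is Hilbert-Schmidt, and \eqref{eq:K} gives the first claim. For $\xi\in\D_\beta$, \eqref{eq:diff} yields
\begin{equation}\label{eq:imag}
\im\langle\xi,(T(z)-\mu)\xi\rangle=-\frac{\im z}{6\pi^2}\,\|G_z\xi\|^2,
\end{equation}
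so the kernel is trivial for non-real $z$.
\end{proof}

\begin{theorem}\label{thm:class}
Let $\alpha\in\R$. For $\beta\in\R\cup\{\infty\}$ let $\HH$ be the restriction of $\mathring H^*$ to the functions that satisfy the TMS condition and have charge in $\D_\beta$.
\begin{itemize}
\item[(i)] $\HH$ is self-adjoint. If $z\notin[\Sigma,\infty)$ and $T(z)-\mu$ is injective on $\D_\beta$, in particular if $z\notin\R$, then
\begin{equation}\label{eq:krein}
(\HH-z)^{-1}=(H_0-z)^{-1}+\frac1{2\pi^2}\,G_z\,(T(z)-\mu)^{-1}\,\tau(H_0-z)^{-1}.
\end{equation}
\item[(ii)] The operators $\HH$ are pairwise distinct, and they are all the TMS extensions of $\mathring H$ with parameter $\alpha$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Symmetry follows from \eqref{eq:green}. By \eqref{eq:dec} and \eqref{eq:bc}, the equation $(\HH-z)g=\psi$ means that $\phi=(H_0-z)^{-1}\psi$ and $2\pi^2(T(z)-\mu)\xi=\tau\phi$ with $\xi\in\D_\beta$. Lemma \ref{lem:fred} gives its unique solution \eqref{eq:krein}. Taking $z=\pm\ii$ proves self-adjointness.

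(ii) Since $G_z$ is injective and $G_{\bar z}^*$ has dense range, the resolvent \eqref{eq:krein} determines $(T(z)-\mu)^{-1}$. It therefore determines the range $\D_\beta$ of that operator, and hence $\beta$.

Let now $g$ be any function satisfying the TMS condition. By \eqref{eq:bc}, $T(-1)\xi\in H^{-1/2}$. Lemma \ref{lem:iso} for the non-radial part and Lemma \ref{lem:reg}(i) for the radial part give $\xi\in L^2$. Then $T(-1)\xi\in L^2$ by \eqref{eq:bc}, and Lemmas \ref{lem:iso} and \ref{lem:reg}(ii) give $\xi\in\D$.

By \eqref{eq:green}, the pairs $(A,B)$ arising from the domain of a TMS extension form a subspace of $\C^2$ on which $\overline{A'}B-\overline{B'}A$ vanishes. Such a subspace is contained in the complex span of a real vector, that is, in one of the lines \eqref{eq:lineAB}. So the extension is contained in some $\HH$, and both are self-adjoint.
\end{proof}

\begin{remark}
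Formula \eqref{eq:krein} is of Kre\u\i n type, as in \cite{Pos}. Part (ii) shows that the Friedrichs realisation chosen in \cite[Sect.~5]{M} for $\ell\geqslant1$ is the only possible one. Our $\beta$ corresponds to the asymptotics $p^{-2}(\cos(s_0\log p)+\beta\sin(s_0\log p))$ used in \cite{M}, with the value $\beta=\infty$ added. We impose this asymptotics on the whole charge, and we do not use the decomposition of charges in \cite[Sect.~6.3--6.5]{M}.
\end{remark}

\section{Bound states}

\subsection{The universal phase}

Let $V(x):=1/\cosh x$ and $\varsigma(x):=V(x)^{1/2}\sin s_0x$. On the odd functions of $L^2(\R)$ consider the bounded self-adjoint operator
\[
\mathsf S\psi:=V\psi+V^{1/2}\big(\nu*(V^{1/2}\psi)\big).
\]
It contains no parameter. Since $\mathsf S-V$ is Hilbert-Schmidt, the essential spectrum of $\mathsf S$ is $[0,1]$. The function
\begin{equation}\label{eq:delta}
M(t):=\frac t{\gamma_1}\,\langle\varsigma,(1-t\mathsf S)^{-1}\varsigma\rangle
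\end{equation}
is thus meromorphic near $(-\infty,1)$. Its poles are simple, and $M'=\gamma_1^{-1}\|(1-t\mathsf S)^{-1}\varsigma\|^2>0$ between them. We define $\delta$ as the continuous branch of $\arctan M$ on $(-\infty,1)$ with $\delta(0)=0$. Then $\delta$ is real analytic, $\delta'>0$, and
\[
\delta'(0)=\frac{\|\varsigma\|^2}{\gamma_1}=\frac\pi{2\gamma_1}\Big(1-\frac1{\cosh\pi s_0}\Big).
\]

\begin{lemma}\label{lem:phase}~
\begin{itemize}
\item[(i)] For $t<1$ the solutions of \eqref{eq:radial} are the multiples of one solution, which has $(A,B)=(\cos\delta(t),\sin\delta(t))$.
\item[(ii)] The map $t\mapsto te^{\delta(t)/s_0}$ is an increasing analytic diffeomorphism of $(-\infty,1)$ onto a bounded interval $(-c_-,c_+)$.
\item[(iii)] $s_0\log(2c_-)\in\varphi_0+\pi\mathbb Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) With $\psi:=V^{1/2}\theta$, Lemma \ref{lem:reg}(ii) turns \eqref{eq:radial} into
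\[
(1-t\mathsf S)\psi=A\varsigma,\qquad B=t\gamma_1^{-1}\langle\varsigma,\psi\rangle .
\]
If $1-t\mathsf S$ is invertible, the claim is immediate. In general, $[\cdot,\cdot]$ vanishes on the solution space, and $(A,B)$ determines the solution by Proposition \ref{prop:vanish}(ii). So this space has dimension at most one. If $1-t\mathsf S$ has a kernel, a non-zero element of it has $A=0$ and hence $B\ne0$. Then $M$ has a pole at $t$, and $\cos\delta(t)=0$. Consequently $\psi_t:=\cos\delta(t)\,(1-t\mathsf S)^{-1}\varsigma$ extends analytically to all $t<1$ and is the required solution.

(ii) and (iii). Fix $\mu$. For $\kappa>\max\{\mu,0\}$ let $\xi_\kappa$ be the charge corresponding to $\psi_{\mu/\kappa}$ at the scale $\kappa$, and set $g_\kappa:=G_{-\kappa^2}\xi_\kappa$. This function is non-zero, depends continuously on $\kappa$, satisfies the TMS condition, and obeys $\mathring H^*g_\kappa=-\kappa^2g_\kappa$. By \eqref{eq:ptail}, the coefficients of $\xi_\kappa$ at the scale $1$ are $(\cos\Theta,-\sin\Theta)$, where $\Theta(\kappa):=s_0\log\kappa-\delta(\mu/\kappa)$. So \eqref{eq:green} gives
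\[
(\kappa'^2-\kappa^2)\langle g_{\kappa'},g_\kappa\rangle=8\sqrt3\,\pi^3\gamma_1\sin\big(\Theta(\kappa')-\Theta(\kappa)\big).
\]
Dividing by $\kappa'-\kappa$ and letting $\kappa'\to\kappa$, we find $\Theta'(\kappa)>0$. Equivalently, $s_0+t\delta'(t)>0$ for all $t<1$. Thus $te^{\delta(t)/s_0}$ has a positive derivative, and its range is an interval $(-c_-,c_+)$ with $c_\pm\in(0,\infty]$.

To see that $c_+<\infty$, consider $(1-V)^{-1/2}(\mathsf S-V)(1-V)^{-1/2}$. On odd functions it has the kernel
\[
\frac{\nu(x-y)-\nu(x+y)}{2\sqrt{(\cosh x-1)(\cosh y-1)}} .
\]
The numerator is $O(|xy|)$, because $\nu$ is even and $\nu''$ is bounded. So this operator is Hilbert-Schmidt. By the Birman-Schwinger principle, $\mathsf S$ has finitely many eigenvalues above $1$. Hence $M$ has finitely many poles in $(0,1)$, and $\delta$ is bounded there.

Finally, let $\mu<0$, and choose $\kappa_*$ with $s_0\log(2|\mu|/\kappa_*)=\varphi_0$. By Proposition \ref{prop:zero}, $\mu$ is a simple eigenvalue of $T(0)$ on the radial charges of $\D_\beta$. It is isolated, because by Lemma \ref{lem:fred} and norm continuity none of the operators $T(-\kappa^2)$, $\kappa\geqslant0$, has negative essential spectrum. So for small $\kappa$ it continues to an eigenvalue $\mu(\kappa)$ of $T(-\kappa^2)$, which depends continuously on $\kappa$. By (i) and \eqref{eq:lineAB},
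\[
\mu(\kappa)=\kappa_n\,te^{\delta(t)/s_0},\qquad t=\mu(\kappa)/\kappa,
\]
and the integer $n$ is constant by continuity. As $\kappa\downarrow0$ we have $t\to-\infty$, and we obtain $|\mu|=c_-\kappa_n$. This proves $c_-<\infty$ and (iii).
\end{proof}

\subsection{Eigenvalues up to the three-atom threshold}

\begin{theorem}\label{thm:bound}
Let $\alpha\in\R$ and $\beta\in\R\cup\{\infty\}$.
\begin{itemize}
\item[(i)] The spectrum of $\HH$ below $\Sigma$ consists of one eigenvalue $E_n$ for each $n\in\mathbb Z$ such that $-c_-\kappa_n<1/a<c_+\kappa_n$. It is given by
\begin{equation}\label{eq:law}
E_n=-\kappa_n^2\,e^{2\delta(t)/s_0},\qquad\text{where $t<1$ solves}\quad te^{\delta(t)/s_0}=\frac1{a\kappa_n}.
\end{equation}
\item[(ii)] $\HH$ has no eigenvalue in $[\Sigma,0)$.
\item[(iii)] Zero is an eigenvalue if and only if
\begin{equation}\label{eq:aminus}
\frac1a=-\frac12\,e^{\varphi_0/s_0}\,\kappa_n\qquad\text{for some }n\in\mathbb Z,
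\end{equation}
with $\varphi_0$ as in \eqref{eq:phi0}. These are exactly the left endpoints of the intervals in \textup{(i)}.
\end{itemize}
All these eigenvalues are simple and have rotation invariant eigenfunctions.
\end{theorem}

\begin{proof}
By \eqref{eq:dec} and \eqref{eq:bc}, the eigenfunctions with energy $-\kappa^2<0$ are the functions $G_{-\kappa^2}\xi$ with $\xi\in\D_\beta$ and $T(-\kappa^2)\xi=\mu\xi$. By Lemma \ref{lem:virial}, $\xi$ is radial. Proposition \ref{prop:vanish}(i) now gives (ii).

For $t=\mu/\kappa<1$, Lemma \ref{lem:phase}(i) and \eqref{eq:lineAB} show that a non-zero solution exists if and only if $\kappa=\kappa_ne^{\delta(t)/s_0}$ for some $n$, and that it is unique up to a factor. By Lemma \ref{lem:phase}(ii) this is \eqref{eq:law}. All other points below $\Sigma$ lie in the resolvent set, by Theorem \ref{thm:class}(i). This proves (i).

Let $\HH g=0$. Then $hg=\sum_j\xi(\pp_j)$, so $g$ is determined by its charge. In \eqref{eq:dec} with $z=-\lambda$ we have $\phi=\lambda(H_0+\lambda)^{-1}g$. By \eqref{eq:diff}, $\tau\phi=\frac\lambda3G_{-\lambda}^*g=O(\lambda^{3/4})$ in $L^2$. Letting $\lambda\downarrow0$ in \eqref{eq:bc} gives $T(0)\xi=\mu\xi$. By Lemma \ref{lem:virial} and Proposition \ref{prop:zero}, this equation has a non-zero solution in $\D_\beta$ precisely under \eqref{eq:aminus}. The solution is radial and unique up to a factor.

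Conversely, take that solution $\xi$. Since $p^{-1/2}\xi\in L^2$, \eqref{eq:diff} shows that $g:=h^{-1}\sum_j\xi(\pp_j)$ lies in $\Hb$ and is the limit of $G_{-\lambda}\xi$ as $\lambda\downarrow0$. One has $g=\phi+G_{-1}\xi$ with $\phi=(H_0+1)^{-1}g$. Taking $z=-1$ and $w=-\lambda\to0$ in \eqref{eq:diff} gives $\tau\phi=2\pi^2(T(-1)-\mu)\xi$. So $g\in\D(\HH)$ and $\HH g=0$. The last sentence of (iii) is Lemma \ref{lem:phase}(iii).
\end{proof}

The following is read off from \eqref{eq:law}.

\begin{corollary}
Each $E_n$ is a strictly decreasing analytic function of $1/a$ on its interval of existence. The eigenvalues accumulate at $\Sigma$ if and only if $\alpha=0$. They always diverge to $-\infty$, with
\[
\sqrt{-E_n}=\kappa_n+\frac{\delta'(0)}{s_0\,a}+O\Big(\frac1{a^2\kappa_n}\Big)\qquad\text{as }n\to+\infty .
\]
\end{corollary}

\begin{remark}
For $\alpha=0$ one gets $E_n=-\kappa_n^2$, the sequence of \cite[Theorem 7.4]{M}. Condition \eqref{eq:aminus} reads $|a|\kappa_n\approx1.508$, in agreement with \cite{GME}. The set of zero-energy thresholds is thus explicit, but Lemma \ref{lem:phase}(iii) identifies $c_-$ itself only up to an integer power of $e^{\pi/s_0}$. For $\delta$ and $c_+$ we have no formula more explicit than \eqref{eq:delta}.
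\end{remark}

\section{The continuous spectrum and scattering}

We follow the stationary strategy of Faddeev \cite{Fad}, with a completeness argument in the spirit of Howland \cite{How}. The non-compact large momentum part of the exchange operator is absorbed into $T(z_0)$ through \eqref{eq:K}. The exceptional set of energies, which that strategy usually leaves undetermined, turns out to be empty.

\subsection{Boundary values on the real axis}\label{sec:bv}

Fix a sector, and identify its charges with their reduced functions. For $E>\Sigma$ put $p_E:=(\frac43(E-\Sigma))^{1/2}$. This is the only point where $m_{E+\ii0}$ can be singular.

Let $E_0\in(\Sigma,\infty)\setminus\{0\}$. Choose a compact interval $J\subset(0,\infty)$ around $p_{E_0}$, and then a compact interval $I\subset(\Sigma,\infty)\setminus\{0\}$ around $E_0$. Take them so short that, for all $E\in I$ and $p,q\in J$,
\[
p_E\in\operatorname{int}J,\qquad p^2+q^2-pq>E,\qquad\text{and}\quad\tfrac34p^2>E\ \text{ if }\mu>0 .
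\]
Let $Q:=I+\ii[0,1]$ and $J^c:=\R^+\setminus J$. At real points of $Q$ we take boundary values from above. Let $\iota:=1$ if $\mu>0$ and $\iota:=0$ otherwise, and define the Banach spaces
\[
\X:=C^\iota(J)\oplus L^2(J^c),\qquad\X_\beta:=\X\cap\D_\beta .
\]
Since $X(z_0)$ maps $L^2$ boundedly into $C^\iota(J)$, the map $T(z_0):\X_\beta\to\X$ is an isomorphism. We need two elementary facts.

\smallskip
(a) \emph{The multiplier.} On $Q\times J^c$ the function $m_z(p)$ is bounded, continuous, and uniformly $1+O(p^{-1})$. The functional $v\mapsto\int_Jm_zv\,\ud p$ on $C^\iota(J)$ extends from $\im z>0$ to a norm continuous function on $Q$. For $\mu\leqslant0$ this follows from $|m_z|\leqslant C|p-p_{\re z}|^{-1/2}$. For $\mu>0$ it is the Plemelj-Privalov theorem, because
\begin{equation}\label{eq:pole}
m_z=\frac{d_{z_0}(d_z+\mu)}{\frac34p^2-\mu^2-z}
\end{equation}
and the numerator is smooth on $Q\times J$.

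\smallskip
(b) \emph{The kernel.} Fix a large $R$. For $\max\{p,q\}\geqslant R$ and $z\in Q$, the kernel \eqref{eq:Xl} is smooth and $O(pq/(p^2+q^2))$. For $p,q\leqslant R$ it satisfies
\[
|X_\ell(z;p,q)|\leqslant C\Big(1+\sum_\pm\big|\log|p^2+q^2\pm pq-\re z|\big|\Big),
\]
and it is continuous wherever this bound is finite. The right side is bounded in $L^4((0,R),\ud q)$, uniformly in $z$ and $p$. By Vitali's theorem, $(z,p)\mapsto X_\ell(z;p,\cdot)\in L^2(\R^+)$ is bounded and continuous on $Q\times(0,R]$. The denominator in \eqref{eq:Xl} does not vanish on $J\times J$. If $\mu>0$, it does not vanish on $J\times\R^+$ either. So the kernel is smooth on $J\times J$ and belongs to $C^\iota(J;L^2(\R^+))$, in both cases with continuous dependence on $z\in Q$.

\begin{lemma}\label{lem:compact}
$K(z)$ extends to a norm continuous family on $Q$ of compact operators $\X_\beta\to\X$.
\end{lemma}

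\begin{proof}
Split both variables according to $\R^+=J\cup J^c$. The block on $J^c\times J^c$ is Hilbert-Schmidt from $H^{1/4}$ to $L^2$, and continuous in that norm. Indeed, (a) and (b) apply for $p,q\leqslant R$, and elsewhere \eqref{eq:Kfar} holds uniformly in $z$.

By (a), the two off-diagonal blocks are continuous in $z$, with norms controlled by the $C^\iota(J;L^2)$-norms of the kernels $X_\ell(z)$ and $X_\ell(z_0)$. Kernels of finite rank are dense in that space, so these blocks are compact. The block on $J\times J$ maps $C^\iota(J)$ into $C^{\iota+1}(J)$, continuously in $z$, by (a) and the smoothness of the kernel.
\end{proof}

\subsection{Absence of exceptional energies}

\begin{proposition}\label{prop:invert}
The operator $T(z_0)-K(z):\X_\beta\to\X$ is invertible for every $z\in Q$. Its inverse is norm continuous on $Q$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:compact} it suffices to prove injectivity. For $\im z>0$ this follows from Lemma \ref{lem:fred}. Let $E\in I$ and $T(z_0)v=K(E)v$. For $z=E+\ii\varepsilon$ put $\xi_\varepsilon:=m_zv\in\D_\beta$. Then
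\[
\eta_\varepsilon:=(T(z)-\mu)\xi_\varepsilon=(K(E)-K(z))v\to0\quad\text{in }\X\qquad(\varepsilon\downarrow0).
\]
By (a), $\langle\eta_\varepsilon,\xi_\varepsilon\rangle\to0$. So \eqref{eq:imag} gives
\begin{equation}\label{eq:noflux}
\int_{\R^6}\frac\varepsilon{(h-E)^2+\varepsilon^2}\,\big|\xi_\varepsilon(\pp_1)+\xi_\varepsilon(\pp_2)+\xi_\varepsilon(\pp_3)\big|^2\,\ud\pp_1\ud\pp_2\to0 .
\end{equation}

\emph{Step 1: the atom-dimer wave vanishes.} Let $\mu>0$. Restrict \eqref{eq:noflux} to $p_1\in J$ and $R\leqslant p_2\leqslant2R$, with $R$ so large that $p_2,p_3\notin J$. On this set $h$ is bounded, and the last two summands are bounded in $L^2$. Therefore $\varepsilon\int_J|m_zv|^2\ud p\to0$. By \eqref{eq:pole} the limit is a positive multiple of $|v(p_E)|^2$. So $v(p_E)=0$, and since $v\in C^1(J)$, the $\xi_\varepsilon$ are uniformly bounded on $J$.

For every $\mu$ we conclude that $\xi_\varepsilon\to\xi:=m_Ev$ in $L^1(J)\oplus L^2(J^c)$. By (b), $X(z)$ is uniformly bounded from this space to $L^2_{\mathrm{loc}}$. Hence
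\begin{equation}\label{eq:hom}
(d_E-\mu)\,\xi=\lim_{\varepsilon\downarrow0}X(E+\ii\varepsilon)\xi\qquad\text{in }L^2_{\mathrm{loc}} .
\end{equation}
If $E<0$, then $\mu>0$, $\xi\in\D_\beta$, and $T(E)\xi=\mu\xi$. Lemma \ref{lem:virial} and Proposition \ref{prop:vanish}(i) give $\xi=0$. From now on let $E>0$.

\emph{Step 2: the charge is a collision invariant.} Let $\mathbb B:=\{\frac34p^2<E\}$ and $w(p):=(E-\frac34p^2)^{1/2}$. Equip the shell $\mathbb S:=\{h=E\}$ with the probability measure proportional to $\ud\pp_1\ud\pp_2/\ud h$. This measure is permutation invariant, and each $\pp_j$ has a density proportional to $w$ on $\mathbb B$. By (a), $\xi\in L^2(\mathbb B,w\,\ud\pp)$, and $\xi_\varepsilon\to\xi$ in $L^2$ on compact subsets of $\mathbb B$.

Let $\mathbb S'\subset\mathbb S$ be a compact set on which all three momenta lie in $\mathbb B$. By the strong continuity of dilations, $\sum_j\xi_\varepsilon(\rho\pp_j)\to\sum_j\xi(\pp_j)$ in $L^2(\mathbb S')$ as $(\varepsilon,\rho)\to(0,1)$. Restricting \eqref{eq:noflux} to the union of the sets $\rho\mathbb S'$ with $|\rho-1|\leqslant\varepsilon$, we find
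\begin{equation}\label{eq:invariant}
\xi(\pp_1)+\xi(\pp_2)+\xi(\pp_3)=0\qquad\text{a.e.~on }\mathbb S .
\end{equation}

\emph{Step 3: the charge is a polynomial on $\mathbb B$.} We use an averaging operator of the kind that appears in the analysis of the Kac model \cite{CCL}. Let $(\mathcal M\xi)(\pp)$ be the mean of $\xi$ over the sphere with centre $-\pp/2$ and radius $w(p)$. This is the conditional expectation of $\xi(\pp_2)$ on $\mathbb S$ given $\pp_1=\pp$. So $\mathcal M$ is a self-adjoint contraction on $L^2(\mathbb B,w\,\ud\pp)$, and \eqref{eq:invariant} implies $\mathcal M\xi=-\frac12\xi$.

On reduced functions $\mathcal M$ has the kernel
\[
w(p)^{-1}P_\ell(u)\,\mathbf 1_{\{|u|<1\}},\qquad u=\frac{E-p^2-q^2}{pq}.
\]
Since $1/w$ is integrable, $\mathcal M$ is Hilbert-Schmidt on our sector. Its eigenspace there for the eigenvalue $-\frac12$ is thus finite-dimensional. Next, if $\Pi$ is a polynomial, the mean of $\Pi(\kk-\pp/2)$ over $|\kk|=r$ is a polynomial $\Pi^\sharp(\pp,r^2)$, of no larger degree in $(\pp,r)$. So $\mathcal M$ preserves the polynomials of degree at most $n$, for each $n$. The sector is therefore an orthogonal sum of finite-dimensional invariant spaces of polynomials, and only finitely many of them contribute to the eigenspace. Consequently $\xi$ coincides on $\mathbb B$ with a polynomial $\Pi$, and
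\begin{equation}\label{eq:poly}
\Pi^\sharp(\pp,E-\tfrac34p^2)=-\tfrac12\Pi(\pp)\qquad\text{for all }\pp\in\R^3 .
\end{equation}

\emph{Step 4: unique continuation.} Take $R>10\sqrt E$ and write $\xi=\mathbf 1_{\{q<R\}}\Pi+\xi'$. Then $\xi'\in L^1+L^2$ vanishes on $\mathbb B$. For $\qq\notin\mathbb B$ the quantity
\[
h-E=|\pp+\tfrac12\qq|^2+(\tfrac34q^2-E)
\]
can vanish only if $p=\sqrt{E/3}$. Locally uniformly in $p>\sqrt{E/3}$ it is bounded below by $c(1+q^2)$. Hence $X(E+\ii0)\xi'$ is real analytic in that region.

Now let $p<R/4$, and compute $X(z)(\mathbf 1_{\{q<R\}}\Pi)$ in polar coordinates for $\kk=\qq+\pp/2$. The region $|\kk|>R/2$ contributes a function analytic in $\pp$ and in $z$ near $E$, because the denominator does not vanish there and the upper limit of integration is analytic in $\pp$. The remaining part is
\[
\frac4\pi\int_0^{R/2}\frac{r^2\,\Pi^\sharp(\pp,r^2)}{r^2+d_z^2}\,\ud r=-2d_z\,\Pi^\sharp(\pp,-d_z^2)+(\text{a function analytic in }\pp,z).
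\]
To see this, divide the numerator by $r^2+d_z^2$ with remainder, and use
\[
\int_0^{R/2}\frac{\ud r}{r^2+d_z^2}=\frac\pi{2d_z}-\int_{R/2}^\infty\frac{\ud r}{r^2+d_z^2}.
\]
By \eqref{eq:poly}, $-2d_z\Pi^\sharp(\pp,-d_z^2)\to d_E\Pi$ as $z\to E$.

Inserting this in \eqref{eq:hom}, we see that $(d_E-\mu)(\xi-\Pi)$ agrees a.e.~with a real analytic function on the connected set $\sqrt{E/3}<p<R/4$. It vanishes on the part $p<2\sqrt{E/3}$, which lies in $\mathbb B$, and hence on the whole set. As $R$ is arbitrary, $\xi=\Pi$ a.e.~on $\R^3$. But $\xi$ is square integrable at infinity. So $\xi=0$ and $v=0$.
\end{proof}

\subsection{Asymptotic completeness}

For $\mu>0$ the normalised dimer wave function is $\chi(k):=\sqrt\mu\,\pi^{-1}(k^2+\mu^2)^{-1}$. With $k_j^2:=h-\frac34p_j^2$, define on $\Hb\oplus L^2(\R^3)$
\[
\Has:=H_0\oplus(\tfrac34p^2-\mu^2),\qquad\mathcal J(\phi,\zeta):=\phi+\frac1{\sqrt3}\sum_{j=1}^3\zeta(\pp_j)\chi(k_j)\in\Hb .
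\]
For $\mu\leqslant0$ the second summands are omitted.

\begin{theorem}\label{thm:cont}
Let $\alpha\in\R$ and $\beta\in\R\cup\{\infty\}$.
\begin{itemize}
\item[(i)] $\sigma_{\mathrm{ess}}(\HH)=\sigma_{\mathrm{ac}}(\HH)=[\Sigma,\infty)$ and $\sigma_{\mathrm{sc}}(\HH)=\emptyset$.
\item[(ii)] $\HH$ has no eigenvalues other than those of Theorem \ref{thm:bound}. In particular, it has none in $[\Sigma,\infty)$ unless \eqref{eq:aminus} holds, and in that case only the simple eigenvalue $0$.
\item[(iii)] The wave operators
\[
\Omega_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{\ii t\HH}\mathcal Je^{-\ii t\Has}
\]
exist and are isometric. The range of each is the orthogonal complement of the eigenfunctions of $\HH$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $H:=\HH$.

\emph{Existence.} Let $f=(\phi,\zeta)$, with $\phi$ a Schwartz function and $\zeta\in C_0^\infty(\R^3\setminus\{0\})$. Put $c:=\sqrt{\mu/3}/\pi$; if $\mu\leqslant0$, all terms containing $\zeta$ are to be dropped. One checks that
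\[
(h-\ii)\mathcal Jf=\mathcal J(\Has-\ii)f+c\sum_j\zeta(\pp_j).
\]
Thus $\mathcal Jf=\phi'+G_\ii(c\zeta)$ with $\phi':=(H_0-\ii)^{-1}\mathcal J(\Has-\ii)f$. Direct integration shows that $\mathcal Jf$ satisfies \eqref{eq:TMS} up to the additional term
\[
b_f(\pp):=(\tau\phi)(\pp)+2c\int\frac{\zeta(\qq)\,\ud\qq}{|\pp+\frac12\qq|^2+\mu^2}
\]
on the right. In other words, $\tau\phi'=2\pi^2(T(\ii)-\mu)c\zeta+b_f$. Then \eqref{eq:krein} gives
\begin{equation}\label{eq:cook}
\|(H-\ii)^{-1}\mathcal J(\Has-\ii)f-\mathcal Jf\|\leqslant C\|b_f\|_{L^2}.
\end{equation}
For $f_t:=e^{-\ii t\Has}f$ one has $\|b_{f_t}\|=O(|t|^{-3/2})$. This follows from the free dispersive estimate in $\qq+\pp/2$ for the first term of $b_{f_t}$, and from non-stationary phase for the second.

The derivative of $e^{\ii tH}(H-\ii)^{-1}\mathcal Jf_t$ has norm equal to the left side of \eqref{eq:cook} for $f_t$. So this vector converges as $t\to\pm\infty$. Apply this with $(\Has-\ii)f$ in place of $f$, and use \eqref{eq:cook} once more: $e^{\ii tH}\mathcal Jf_t$ converges. By density, $\Omega_\pm$ exist.

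The cross terms in $\|\mathcal Jf_t\|^2$ are integrals of $L^1$-functions against $e^{\ii t\Phi}$, with $\Phi=\frac34(p_i^2-p_j^2)$, $i\neq j$, or $\Phi=\pm(k_j^2+\mu^2)$. Since $\nabla\Phi\ne0$ a.e., they tend to zero. So $\Omega_\pm$ are isometric. They intertwine $\Has$ and $H$, and the spectrum of $\Has$ is $[\Sigma,\infty)$ and purely absolutely continuous.

\emph{Completeness.} Let $\mathsf P$ be the orthogonal projection onto $(\operatorname{ran}\Omega_+)^\perp$. It commutes with $H$, and
\begin{equation}\label{eq:Pdecay}
\mathsf P\mathcal Je^{-\ii t\Has}f\to0\qquad\text{as }t\to+\infty,\text{ for every }f .
\end{equation}
Fix an interval $I$ and a sector as in Subsect.~\ref{sec:bv}. For $\Hb$-valued functions $F$ of $z$ define the seminorm
\[
\mathcal N(F):=\limsup_{\varepsilon\downarrow0}\Big(\frac\varepsilon\pi\int_I\|\mathsf PF(E+\ii\varepsilon)\|^2\,\ud E\Big)^{1/2}.
\]
It vanishes on constants. By Plancherel's theorem it also vanishes on $\ii\int_0^\infty e^{\ii zt}\Psi(t)\,\ud t$ whenever $\Psi$ is bounded and $\mathsf P\Psi(t)\to0$. So \eqref{eq:Pdecay} gives $\mathcal N((H_0-z)^{-1}\psi)=0$ for all $\psi\in\Hb$. We claim that also
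\begin{equation}\label{eq:claim}
\mathcal N(G_zm_zv)=0\qquad\text{for every }v\in\X_\beta .
\end{equation}

To prove it, use the variables $\pp=\pp_1$ and $\kk=\pp_2+\pp_1/2$. Let $\mathsf h$ be the one-centre point interaction in $\kk$ with scattering length $a$, whose domain is described by the two-body version of \eqref{eq:TMS}. Its resolvent differs from that of $k^2$ by rank one, its wave operators are complete, and its singular subspace is $\C\chi$ if $\mu>0$ and trivial otherwise \cite[Chapter I.1]{AGHH}. Let $H_1:=\frac34p^2+\mathsf h$ on $L^2(\R^6)$, and let $\mathcal S$ be the orthogonal projection onto $\Hb$. Then
\[
G_zm_zv=3\mathcal SF_1(z),\qquad F_1(z):=\frac{(m_zv)(\pp)}{k^2+d_z^2}.
\]
At fixed $\pp$ one has
\[
\int_{k<R}F_1(z)\,\ud\kk=(4\pi R+\alpha)m_zv-2\pi^2d_{z_0}v+o(1),
\]
and the second term on the right does not depend on $z$. Hence $F_1(z)-F_1(\ii)$ lies in $\D(\mathsf h)$ for a.e.~$\pp$, and
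\[
F_1(z)=F_1(\ii)+(z-\ii)(H_1-z)^{-1}F_1(\ii).
\]
By two-body completeness there is an $f$ with $\mathcal Se^{-\ii tH_1}F_1(\ii)-\mathcal Je^{-\ii t\Has}f\to0$ as $t\to+\infty$. Together with \eqref{eq:Pdecay}, this proves \eqref{eq:claim}.

Next, for $z=E+\ii\varepsilon\in Q$ with $\varepsilon>0$ one has $\varepsilon=2\re d_z\,|\im d_z|$. So \eqref{eq:diff} gives
\begin{equation}\label{eq:uniform}
\varepsilon\|G_zm_zv\|^2\leqslant18\pi^2\int|\im d_z|\,|m_z|^2|v|^2\,\ud p\leqslant C\|v\|_\X^2 .
\end{equation}
For the last step, note that the weight $|\im d_z||m_z|^2=d_{z_0}\im m_z$ is uniformly bounded on $J^c$, and that its integral over $J$ is uniformly bounded by (a).

Let $\psi\in\Hb$ be a Schwartz function that transforms under rotations as the spherical harmonic of our sector. Then $\tau(H_0-z)^{-1}\psi$ belongs to that sector. By Parseval's identity in $\kk$, it equals
\[
\int|\mathbf y|^{-1}e^{-d_z(p)|\mathbf y|}\,\widetilde\psi(\pp,\mathbf y)\,\ud\mathbf y
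\]
for a Schwartz function $\widetilde\psi$. So it extends to a continuous $\X$-valued function on $Q$. By \eqref{eq:K}, \eqref{eq:krein}, and Proposition \ref{prop:invert},
\[
(H-z)^{-1}\psi=(H_0-z)^{-1}\psi+G_zm_zv(z),
\]
with $v:Q\to\X_\beta$ continuous. For small $\varepsilon$, the function $v(E+\ii\varepsilon)$ is uniformly approximated by step functions of $E$ that do not depend on $\varepsilon$. Thus \eqref{eq:claim} and \eqref{eq:uniform} yield $\mathcal N((H-z)^{-1}\psi)=0$. By Stone's formula, $\mathbf 1_{\operatorname{int}I}(H)\mathsf P\psi=0$.

Such functions $\psi$, over all sectors, span a dense subspace, and the intervals $\operatorname{int}I$ cover $(\Sigma,\infty)\setminus\{0\}$. Therefore
\[
\operatorname{ran}\Omega_+=\operatorname{ran}\mathbf 1_{(\Sigma,\infty)\setminus\{0\}}(H).
\]
The same holds for $\Omega_-$, because complex conjugation commutes with $H$, $\Has$, and $\mathcal J$. So $H$ is purely absolutely continuous on $(\Sigma,\infty)\setminus\{0\}$, and is unitarily equivalent to $\Has$ there. The rest of the real line is covered by Theorem \ref{thm:bound}, and all three claims follow.
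\end{proof}

\begin{thebibliography}{99}

\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H\o egh-Krohn, and H.~Holden, \emph{Solvable Models in Quantum Mechanics}, 2nd ed., AMS Chelsea, 2005.

\bibitem{BCFT} G.~Basti, C.~Cacciapuoti, D.~Finco, and A.~Teta, \emph{Three-body Hamiltonian with regularized zero-range interactions in dimension three}, Ann. Henri Poincar\'e 24 (2023), 223--276.

\bibitem{BT} G.~Basti and A.~Teta, \emph{On the quantum mechanical three-body problem with zero-range interactions}, arXiv:1601.08129.

\bibitem{BH} E.~Braaten and H.-W.~Hammer, \emph{Universality in few-body systems with large scattering length}, Phys. Rep. 428 (2006), 259--390.

\bibitem{CCL} E.~A.~Carlen, M.~C.~Carvalho, and M.~Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. 191 (2003), 1--54.

\bibitem{CW} Y.~Castin and F.~Werner, \emph{Single-particle momentum distribution of an Efimov trimer}, Phys. Rev. A 83 (2011), 063614.

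\bibitem{Danilov} G.~S.~Danilov, \emph{On the three-body problem with short-range forces}, Sov. Phys. JETP 13 (1961), 349--355.

\bibitem{Efimov} V.~Efimov, \emph{Weakly-bound states of three resonantly-interacting particles}, Sov. J. Nucl. Phys. 12 (1971), 589--595.

\bibitem{Fad} L.~D.~Faddeev, \emph{Mathematical Aspects of the Three-Body Problem in the Quantum Scattering Theory}, Israel Program for Scientific Translations, 1965.

\bibitem{FFT} D.~Fermi, D.~Ferretti, and A.~Teta, \emph{Rigorous derivation of the Efimov effect in a simple model}, Lett. Math. Phys. 113 (2023), 113.

\bibitem{GM} M.~Gallone and A.~Michelangeli, \emph{Self-Adjoint Extension Schemes and Modern Applications to Quantum Hamiltonians}, Springer, 2023.

\bibitem{GME} A.~O.~Gogolin, C.~Mora, and R.~Egger, \emph{Analytical solution of the bosonic three-body problem}, Phys. Rev. Lett. 100 (2008), 140404.

\bibitem{How} J.~S.~Howland, \emph{Abstract stationary theory of multichannel scattering}, J. Funct. Anal. 22 (1976), 250--282.

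\bibitem{MOG} J.~H.~Macek, S.~Yu.~Ovchinnikov, and G.~Gasaneo, \emph{Exact solution for three particles interacting via zero-range potentials}, Phys. Rev. A 73 (2006), 032704.

\bibitem{MPT} A.~V.~Megretskii, V.~V.~Peller, and S.~R.~Treil, \emph{The inverse spectral problem for self-adjoint Hankel operators}, Acta Math. 174 (1995), 241--309.

\bibitem{MM} A.~M.~Melnikov and R.~A.~Minlos, \emph{On the pointlike interaction of three different particles}, Adv. Soviet Math. 5 (1991), 99--112.

\bibitem{M} A.~Michelangeli, \emph{Models of zero-range interaction for the bosonic trimer at unitarity}, Rev. Math. Phys. 33 (2021), 2150010; arXiv:2006.02426, whose numbering we follow.

\bibitem{MF1} R.~A.~Minlos and L.~D.~Faddeev, \emph{On the point interaction for a three-particle system in quantum mechanics}, Sov. Phys. Dokl. 6 (1962), 1072--1074.

\bibitem{MF2} R.~A.~Minlos and L.~D.~Faddeev, \emph{Comment on the problem of three particles with point interactions}, Sov. Phys. JETP 14 (1962), 1315--1316.

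\bibitem{MGE} C.~Mora, A.~O.~Gogolin, and R.~Egger, \emph{Exact solution of the three-boson problem at vanishing energy}, C. R. Physique 12 (2011), 27--38.

\bibitem{Pos} A.~Posilicano, \emph{A Kre\u\i n-like formula for singular perturbations of self-adjoint operators and applications}, J. Funct. Anal. 183 (2001), 109--147.

\bibitem{STM} G.~V.~Skornyakov and K.~A.~Ter-Martirosyan, \emph{Three body problem for short range forces. I. Scattering of low energy neutrons by deuterons}, Sov. Phys. JETP 4 (1957), 648--661.

\bibitem{Tit} E.~C.~Titchmarsh, \emph{Introduction to the Theory of Fourier Integrals}, 2nd ed., Oxford University Press, 1948.

\bibitem{Wang} Z.~Wang, \emph{Logarithmic structure of the Efimov function and universal relations at the three-atom threshold}, arXiv:2612.35019.

\end{thebibliography}

\end{document}
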